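\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,enumerate,dsfont}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\One}{\mathds{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Compactness of polynomial Schr\"odinger semigroups]{Compactness of Schr\"odinger semigroups with polynomial kinetic and potential energy}
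\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ and $V$ be arbitrary nonnegative polynomials on $\RR^d$. We prove that $T(D)+V(x)$ has empty essential spectrum if and only if the classical energy $T(\xi)+V(x)$ tends to infinity after finitely many terms $|\{f,g\}/(fg)|$, with $f,g$ polynomials on phase space, have been added to it. No ellipticity or nondegeneracy is assumed.

For these operators the relative compactness criterion of Simon and of Lenz, Stollmann and Wingert turns out to be necessary as well as sufficient. A compact semigroup is automatically of trace class. Compactness does not depend on Planck's constant, and it can be decided by an algorithm.
\end{abstract}

\maketitle

\section*{Introduction}

A quantum particle can be confined although its classical counterpart is not. This was noticed by Rellich \cite{Re}, and the standard example is $-\Delta+x_1^2x_2^2$. For the Laplacian the phenomenon is completely understood through the capacity criteria of Molchanov \cite{Mo} and Maz'ya and Shubin \cite{MS}. For a general kinetic energy $H_0\ge0$, Simon \cite{Si} and Lenz, Stollmann and Wingert \cite{LSW} gave a sufficient condition: the spectrum of $H_0+V$ is discrete if the indicator functions of the sublevel sets of $V$ are $H_0$-relatively compact. When $H_0$ controls a Sobolev norm, it is enough that these sets be thin at infinity \cite[Section 4]{LSW}.

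This leaves two questions. What does relative compactness mean when the kinetic energy is as degenerate as the potential? And is it the only way to obtain discrete spectrum? We answer both for all operators
\[ H=T(D)+V(x),\qquad D=-i\nabla,\qquad T,V\ge0\ \text{polynomials on }\RR^d. \]
The answer cannot be read off from $T$ and $V$ separately. The operators
\[ (\partial_1^2-\partial_2^2)^2+x_1^2x_2^2\qquad\text{and}\qquad 4\partial_1^2\partial_2^2+x_1^2x_2^2 \]
differ by a rotation of $T$, and only the first has discrete spectrum.

Our main result is Theorem \ref{thm:main}. It says that $\sigma_{ess}(H)=\emptyset$ if and only if
\begin{equation}\label{eq:crit}
 T(\xi)+V(x)+\sum_{j=1}^n\Bigl|\frac{\{f_j,g_j\}}{f_jg_j}(x,\xi)\Bigr|\longrightarrow\infty\quad\text{as }|(x,\xi)|\to\infty \tag{$\star$}
\end{equation}
for some polynomials $f_j,g_j$ on phase space. The added terms penalize the points at which two observables are smaller than Heisenberg's inequality allows. For $-\Delta+x_1^2x_2^2$ one can take $|x_1\xi_1|^{-1}+|x_2\xi_2|^{-1}$. The theorem also shows that discreteness is equivalent to the condition of \cite{Si,LSW} and to a global subelliptic estimate.

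The idea that low spectrum corresponds to curved unit boxes in phase space is due to Fefferman and Phong \cite{FP,Fe}, who developed it for operators of second order. Second order operators with polynomial electric and magnetic fields were treated by Helffer and Nourrigat \cite{HN} and Helffer and Mohamed \cite{HM}. There a nilpotent Lie algebra is available, and in our setting it is not. Nicola \cite{Ni} characterized discreteness for polynomial symbols of any order in the anti-Wick quantization. That criterion involves averages over Euclidean balls and does not carry over to $T(D)+V(x)$, as the second operator above shows. An uncertainty principle for neighborhoods of quadrics is contained in \cite{SVW}. We know of no earlier necessary and sufficient condition covering arbitrary $T$ and $V$.

Section 1 develops a calculus of wave packets with semialgebraic phases. Its constants depend on the complexity of the packets, but its exponents do not. This allows us to iterate it in Section 2, where the sufficiency of \eqref{eq:crit} is proved. Section 3 contains the converse. If \eqref{eq:crit} always fails, we construct a valuation on phase space and from it a family of unit boxes that escapes to infinity with bounded energy. Reduction modulo a prime then shows that quantization keeps the energy bounded. Consequences and examples are collected in Section 4.

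\section{Wave packets and their Fourier transforms}

The objects of this section depend on a large number $R$ and possibly on further parameters. A set or map is \emph{tame} if it is semialgebraic and its complexity is bounded independently of $R$ and of these parameters. We freely use the Tarski--Seidenberg theorem, smooth cell decomposition, uniform finiteness and the polynomial growth of semialgebraic functions; see \cite{BCR,vdD}. Tame maps are smooth off a tame null set, and statements about derivatives hold almost everywhere.

We fix a bound $m\ge1$ for the degrees of $T$ and $V$. The letter $\cL$ stands for a factor $C(\log R)^C$, where $C$ may depend on the complexity bounds and all other fixed data, and $A\lesssim B$ means $A\le\cL B$. In contrast, \emph{an exponent $O(1)$ depends only on $d$ and $m$}. We write $A\asymp B$ for two-sided bounds by constants. The number $K$ always satisfies $K\ge R^\kappa$ for a fixed $\kappa>0$, so that $\cL\le K^{1/100}$ for large $R$.

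\begin{lemma}\label{lem:tame}
\begin{enumerate}[(a)]
\item Let $E\subset\RR^d$ and $u:E\to\RR^d$ be tame. Up to a null set, $\{\det u'\ne0\}$ splits into boundedly many tame sets on which $u$ is injective. If $u(E)\subset[-1,1]^d$, then $\int_E|\det u'|\le C$.
\item If $f$ is a tame function without zeros on a subset of $\RR$, then $|\{|f'|>L|f|\}|\le C/L$ for $L>0$.
\item A tame subset of the unit cube of measure at least $c>0$ contains a cube of side $c'>0$, with $c'$ depending only on $c$ and the complexity.
\item A polynomial of degree at most $m$ that is bounded by $1$ on half of $[-r,r]^d$, in measure, is bounded by $C_{d,m}L^m$ on $[-Lr,Lr]^d$ for $L\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Where $u$ is a local diffeomorphism its fibers are discrete, hence of bounded cardinality. Order each fiber lexicographically and change variables.

(b) By scaling let $L=1$. Up to finitely many points, the set consists of boundedly many intervals on which $f$ is smooth. Consider the infimum of $\max_I|f|/\min_I|f|$ over all $f$ of the given complexity and all compact intervals $I$ of length $\lambda$ on which $f$ is $C^1$ with $|f'|>|f|>0$. It is semialgebraic in $\lambda$ and at least $e^\lambda$. So there are no such intervals for large $\lambda$.

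(c) The boundary lies in a hypersurface of bounded degree. It therefore meets at most $Ck^{d-1}$ cubes of a grid of mesh $1/k$.

(d) This is Remez's inequality.
\end{proof}

\begin{definition}
A \emph{packet} is a function $|E|^{-1/2}e^{i\theta}\One_E$, where $E\subset[-R,R]^d$ and $\theta:E\to\RR$ are tame and $|E|>0$.

Let $W$ be a real polynomial of degree at most $m$ on $\RR^d\times\RR^d$. A tame pair $(E,\theta)$ with $0<|E|<\infty$ has \emph{$W$-level $K$} if there is a tame \emph{chart} $a:E\to[-1,1]^d$ such that, almost everywhere on $E$,
\[ |\det a'|\ge\frac1{K|E|},\qquad \bigl|W\bigl(x,\nabla(\theta+\alpha\cdot a)(x)\bigr)\bigr|\le K\quad\text{for all }\alpha\in[-1,1]^d. \]
\end{definition}

Level $K$ implies level $K'$ for $K'\ge K$. It also implies level $KK'$ for every tame subset of measure at least $|E|/K'$.

We write $\cP$ for the closed absolutely convex hull in $L^2$ of the packets, and $\cP(W,K)$ for that of the packets of $W$-level $K$. The complexity bound implicit in this notation may increase from the left to the right side of an inclusion. By $\cN$ we denote the \emph{negligible} functions, those of norm $\lesssim R^{-N}$, where $N$ is fixed and as large as we please.

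\begin{lemma}\label{lem:pert}
Let $(E,\theta)$ have $W$-level $K$ with chart $a$. Let $\varphi$ be tame on $E_1\subset E$ with $|\varphi|\le K$. Then on $E_1$, outside a tame set of measure $\lesssim|E|/K$,
\[ |W(x,\nabla(\theta+\varphi+\alpha\cdot a))|\le K^{O(1)}\quad\text{for all }\alpha\in[-1,1]^d. \]
\end{lemma}

\begin{proof}
Write $\nabla\varphi=\sum_j\beta_j\nabla a_j$. Cramer's rule and Lemma \ref{lem:tame}(a) give $\int_{E_1}|\beta|\lesssim K^2|E|$. Thus $|\beta|\le K^3$ outside a set of the required measure, and Lemma \ref{lem:tame}(d) applies.
\end{proof}

Write $x=(s,y)\in\RR\times\RR^{d-1}$. A \emph{strip of width $\ell$} is a tame set $\{(s,y):y\in Y,\ s\in I_y\}$, where each $I_y$ is an open interval with length in $[\ell,2\ell)$. The midpoint of $I_y$ is denoted by $c(y)$.

\begin{lemma}\label{lem:chart}
Fix $n$. Up to a set of measure $R^{-n}$, every tame $E\subset[-R,R]^d$ is the disjoint union of at most $\cL$ tame sets $E'$, each with a tame map $a:E'\to[-1,1]^d$ satisfying $|\det a'|\ge1/|E'|$.
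\end{lemma}

\begin{proof}
Decompose $E$ into cells and discard the fibers shorter than a large negative power of $R$. Sorting the others by length gives at most $\cL$ strips. By induction on $d$, with a larger $n$, we can assume that the base $Y$ of a strip has such a map $b$. Then take $a=((s-c(y))/\ell,b(y))$.
\end{proof}

The Fourier transform in $s$ rotates phase space. Accordingly we put
\[ W^\sharp(\sigma,y;p,\eta)=W(-p,y;\sigma,\eta). \]

\begin{lemma}\label{lem:leg}
Let $E$ be a strip of width $\ell$ and let $(E,\theta_0)$ have $W$-level $K$. Let $\theta$ be tame and $C^2$ in $s$, with $|\theta-\theta_0|\le K$ and $|\theta_{ss}|\asymp\mu\ge\ell^{-2}$. Let $E^*$ be the image of $E$ under $(s,y)\mapsto(\theta_s,y)$, let $s=X(\sigma,y)$ be the inverse, and put $\theta^*=\theta(X,y)-\sigma X$.

Then, after removal of a tame set of measure $\lesssim|E^*|/K$, the pair $(E^*,\theta^*)$ has $W^\sharp$-level $K^{O(1)}$.
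\end{lemma}

\begin{proof}
The fibers of $E^*$ have length $\asymp\ell^*:=\mu\ell\ge1/\ell$, and $|E^*|\asymp\mu|E|$. If $a$ is the chart of $E$, then $b=a(X,y)$ satisfies $|\det b'|\ge c/(K|E^*|)$. This will be the new chart.

Apply Lemma \ref{lem:tame}(a) twice in the single variable $\sigma$. We obtain a tame $G\subset E^*$ with $|E^*\setminus G|\lesssim|E^*|/K$ on which
\[ |b_\sigma|\le K/\ell^*,\qquad |b_{\sigma\sigma}|\le(K/\ell^*)^2,\qquad \operatorname{dist}(X,\partial I_y)\ge\ell/K. \]
Fix $\alpha\in[-K^{-3},K^{-3}]^d$ and put $X_\alpha=X-\alpha\cdot b_\sigma$. On $G$ we have $|X_\alpha-X|\le dK^{-2}/\ell^*$ and $|\alpha\cdot b_{\sigma\sigma}|\le d/(K\mu)$. Hence $(\sigma,y)\mapsto(X_\alpha,y)$ maps $G$ into $E$, with Jacobian of modulus $\asymp1/\mu$. Split $G$ into boundedly many pieces on which this map is injective. On the image of each piece define
\[ \theta_\alpha(X_\alpha,y)=\theta^*+\alpha\cdot b+\sigma X_\alpha. \]
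Since $\partial_\sigma(\theta^*+\alpha\cdot b)=-X_\alpha$, we get $\nabla\theta_\alpha=(\sigma,\nabla_y(\theta^*+\alpha\cdot b))$. Therefore
\begin{equation}\label{eq:same}
 W^\sharp\bigl(\sigma,y;\nabla(\theta^*+\alpha\cdot b)\bigr)=W(X_\alpha,y;\nabla\theta_\alpha).
\end{equation}
Moreover, Taylor's formula and $\theta_s(X,y)=\sigma$ give
\[ |(\theta_\alpha-\theta)(X_\alpha,y)|\le|\alpha\cdot b|+C\mu|X_\alpha-X|^2\le1. \]
Lemma \ref{lem:pert}, applied to $\theta_\alpha-\theta_0$ with $2K$ in place of $K$, shows that \eqref{eq:same} is bounded by $K^{O(1)}$ outside a subset of $G$ of measure $\lesssim\mu|E|/K\asymp|E^*|/K$.

By Fubini's theorem, every point of $G$ outside a set of measure $\lesssim|E^*|/K$ satisfies this bound for at least half of the $\alpha$. At these points Lemma \ref{lem:tame}(d) gives a bound $K^{O(1)}$ for all $\alpha\in[-1,1]^d$. The set where the latter bound holds is tame.
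\end{proof}

Let $\cF_j$ be the unitary Fourier transform in the $j$-th variable, followed by restriction of the dual variable to $[-R,R]$.

\begin{proposition}\label{prop:fourier}
\begin{enumerate}[(a)]
\item $\cF_1\cP\subset\cL\,\cP+\cN$.
\item $\cF_1\cP(W,K)\subset K^2\,\cP(W^\sharp,K^{O(1)})+K^{-1/3}\,\cP+\cN$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to transform one packet, with data $(E,\theta)$.

(1) \emph{Reduction to strips.} Fix a large $n$. Split $E$ according to the sign of $\theta_{ss}$, and according to whether $|\theta_{ss}|$ is below $R^{-2}$, above $R^{2n}$, or in one of the dyadic intervals in between. Decompose these sets into cells with fibers $I_y$.

If $|I_y|\le R^{-n}$ or $|\theta_{ss}|\ge R^{2n}$, van der Corput's lemma and the trivial bound give
\[ \Bigl|\int_{I_y}e^{i(\theta-s\sigma)}\,ds\Bigr|^2\le CR^{-n}|I_y|. \]
These fibers contribute a function of squared norm $\lesssim R^{1-n}$, which is negligible. The others form at most $\cL$ strips. On a strip of width $\ell$ the function $\theta_{ss}$ has one sign, and there is $r\in(0,\ell]$ with
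\begin{equation}\label{eq:r}
 |\theta_{ss}|+\ell^{-2}\asymp r^{-2},\qquad\text{and either } r=\ell\ \text{ or }\ |\theta_{ss}|\asymp r^{-2}.
\end{equation}
Once (a) is known, the strips of measure at most $|E|/K$ contribute an element of $\cL K^{-1/2}\cP+\cN$ in (b). The remaining strips have level $K^2$.

So let $E$ itself be such a strip. Put $\phi=\theta-s\sigma$ and $J_y=\theta_s(I_y,y)$, so that $|J_y|\lesssim\ell r^{-2}$. Note that $|E|^{-1/2}e^{i\psi}\One_F$ belongs to $(|F|/|E|)^{1/2}\cP$ for tame $\psi$ and tame $F\subset[-R,R]^d$.

(2) \emph{The part $|\phi_s|>K/r$.} It consists of at most two intervals $I$ on which $\phi_s$ is monotone and of one sign. On each,
\[ \int_Ie^{i\phi}\,ds=\pm\int_0^{r/K}\Bigl(\int_{I\cap\{|\phi_s|<1/h\}}\phi_se^{i\phi}\,ds\Bigr)dh. \]
The inner integral is a difference of two boundary terms. As functions of $(\sigma,y)$ they have the form $-ie^{i\psi}\One_F$, with tame data and $F\subset\{\operatorname{dist}(\sigma,J_y)<1/h\}$. So this part lies in $w\cP$, where
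\[ w\lesssim\int_0^{r/K}\bigl(r^{-2}+(h\ell)^{-1}\bigr)^{1/2}dh\lesssim K^{-1/2}. \]

(3) \emph{The part $|\phi_s|\le K/r$.} By \eqref{eq:r} this is an interval of length at most $CKr$. Parametrize it by the distance $h$ from its left endpoint. The integral over it becomes $\int_0^{CKr}e^{i\psi_h}\One_{F_h}\,dh$, with tame data and
\[ F_h\subset\{\operatorname{dist}(\sigma,J_y)\le K/r\},\qquad |F_h|/|E|\lesssim Kr^{-2}. \]
Its total weight is thus $\lesssim K^{3/2}$. Steps (2) and (3) use nothing about levels and are valid for $K=1$. This proves (a).

(4) \emph{The level of $(F_h,\psi_h)$.} Put
\[ \tilde\theta=\theta\pm K^6\bigl((s-c(y))/\ell\bigr)^2, \]
with the sign of $\theta_{ss}$. Then $|\tilde\theta_{ss}|\asymp\mu:=r^{-2}+K^6\ell^{-2}$. Let $E^*$ and $\tilde\theta^*$ be as in Lemma \ref{lem:leg}. We have $|E^*|/|E|\lesssim K^6r^{-2}$. Call a set \emph{small} if its measure is $\lesssim K^{-4}r^{-2}|E|$. In particular, sets of measure $\lesssim K^{-10}|E^*|$ are small.

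The fiber of $E^*$ contains the open $K^6/\ell$-neighborhood of $J_y$. So $F_h\setminus E^*$ is empty unless $r/\ell\le K^{-5}$. In that case its measure is $\lesssim K|E|/(r\ell)$, so it is small.

On $F_h\cap E^*$ we have $\psi_h=\theta(s,y)-s\sigma$ at a point $s$ with $|\tilde\theta_s-\sigma|\lesssim K/r+K^6/\ell$. Hence
\[ |\psi_h-\tilde\theta^*|\lesssim K^6+\mu^{-1}(K/r+K^6/\ell)^2\lesssim K^6. \]
Apply Lemma \ref{lem:leg} with $K^{10}$ in place of $K$, and then Lemma \ref{lem:pert} to $\psi_h-\tilde\theta^*$. Outside a small subset of $F_h$ we obtain the bound $K^{O(1)}$ for $W^\sharp$, with the phase $\psi_h$ and the chart of $E^*$. The rest of $F_h$ either has measure at most $K^{-10}|E^*|$ and is small too, or it has level $K^{O(1)}$.

The small sets have total weight $\lesssim Kr\cdot K^{-2}r^{-1}=K^{-1}$. Together with (2) and (3) this proves (b).
\end{proof}

\begin{remark}
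Semialgebraic geometry is used to control oscillatory integrals in \cite{BGZZ} and \cite{CCMRS}. What we need in addition is the transport of the level in (b), with exponents independent of the complexity.
\end{remark}

\section{Polynomial Schr\"odinger semigroups}

Let $H=T(D)+V$ be the form sum on $Q(T(D))\cap Q(V)\subset L^2(\RR^d)$, and let $h$ be its form. The Fourier transform turns $H$ into $\widehat H=V(-D)+T(x)$, an operator of the same kind. We write $z=(x,\xi)$ and $\{f,g\}=\nabla_xf\cdot\nabla_\xi g-\nabla_\xi f\cdot\nabla_xg$.

\begin{definition}
A \emph{Heisenberg function} is a finite sum $U=\sum_j|\{f_j,g_j\}/(f_jg_j)|$, where $f_j,g_j\in\RR[z]$ are nonzero. We set $U=\infty$ where a denominator vanishes.
\end{definition}

For a rational function of $t$ and $w=(w_1,\dots,w_d)$, let $\ord$ be its order of vanishing along $t=0$. Primes and gradients refer to $w$, and $M^{-\top}$ is the inverse transpose of $M$.

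\begin{definition}
An \emph{escaping family} for $H$ consists of $\Phi\in\RR(t,w)^d$ and $\theta\in\RR(t,w)$ with the following properties: $\det\Phi'\ne0$, some component of $\Phi$ has negative order, and $V(\Phi)$ and all coefficients of the polynomial
\[ \alpha\mapsto T\bigl(\Phi'^{-\top}(\nabla\theta+\alpha)\bigr) \]
have nonnegative order.
\end{definition}

The map $(w,\alpha)\mapsto(\Phi,\Phi'^{-\top}(\nabla\theta+\alpha))$ is canonical. So an escaping family describes curved unit boxes of bounded classical energy that go to infinity as $t\to0$.

\begin{theorem}\label{thm:main}
Let $T,V\ge0$ be polynomials on $\RR^d$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\sigma_{ess}(H)=\emptyset$, that is, $e^{-tH}$ is compact for all $t>0$.
\item $T(\xi)+V(x)+U(z)\to\infty$ as $|z|\to\infty$ for some Heisenberg function $U$.
\item $\One_{\{V\le n\}}(x)\One_{\{T\le n\}}(D)$ is compact for every $n$.
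\item $H+1\ge c(|x|^\delta+|D|^\delta)$ in the sense of forms, for some $c,\delta>0$.
\item Neither $H$ nor $\widehat H$ has an escaping family.
\end{enumerate}
\end{theorem}

The implication (iv)$\Rightarrow$(i) is Rellich's compactness criterion. The implication (iii)$\Rightarrow$(i) is a special case of \cite[Corollary 2.3]{LSW}, see also \cite[Theorem 2.2]{Si}: if $H_0\ge0$, $V_+\ge0$ and $\One_{\{V_+\le n\}}\One_{[0,n]}(H_0)$ is compact for all $n$, then $\sigma_{ess}(H_0+V_+-V_-)=\emptyset$ for every $V_-$ that is form small with respect to $H_0+V_+$.

In this section we show that (ii) implies (iii) and (iv). The remaining implications (i)$\Rightarrow$(v)$\Rightarrow$(ii) are proved in Section 3.

\begin{lemma}\label{lem:point}
Let $U$ be a Heisenberg function and $W(\xi,p)=V(-p)$. Suppose that $(E,\theta)$ has $W$-level $K$ and that $E_1\subset E$ is tame with $|E_1|\ge|E|/K$. Then there is a point $(x,\xi)$ with $\xi\in E_1$, $V(x)\le K$ and $U(x,\xi)\lesssim K^4$.
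\end{lemma}

\begin{proof}
By Lemma \ref{lem:tame}(a), there is a tame open $E_2\subset E_1$ on which $\theta$ is smooth and the chart $a$ is a diffeomorphism, with $|a(E_2)|\ge cK^{-2}$. Consider the points
\[ (x,\xi)=\bigl(-\nabla(\theta+\alpha\cdot a)(\xi),\xi\bigr),\qquad\xi\in E_2,\ \alpha\in(-1,1)^d. \]
They satisfy $V(x)\le K$. Since $-x\cdot d\xi=d\theta+\alpha\cdot da$, the functions $(a,\alpha)$ are canonical coordinates on this set. They range over a subset of $[-1,1]^{2d}$ of measure at least $cK^{-2}$. By Lemma \ref{lem:tame}(b) and Fubini's theorem, there is a point at which all logarithmic derivatives of the $f_j$ and $g_j$ with respect to $(a,\alpha)$ are at most $CK^2$ in modulus. At this point $U\lesssim K^4$.
\end{proof}

\begin{proposition}\label{prop:block}
Assume (ii). There is $\delta>0$ such that, for large $R$,
\[ \bigl\|\One_{\{|x|\le R,\ V\le R^\delta\}}(x)\,\One_{\{R/2<|\xi|\le R,\ T\le R^\delta\}}(D)\bigr\|\le R^{-\delta}. \]
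\end{proposition}

\begin{proof}
Since $T+V+U$ is semialgebraic and tends to infinity, it is at least $|z|^\gamma$ for some $\gamma>0$ and all large $|z|$.

Let $\cF=\cF_d\cdots\cF_1$ and $W(\xi,p)=V(-p)$. We apply Proposition \ref{prop:fourier}(b) to the variables in turn, with parameters $K_1=K$ and $K_j=K^{O(1)}$. Choose $K_j$ above the level reached so far, and so large that $K_1^2\cdots K_{j-1}^2K_j^{-1/3}\le K^{-1/3}$. To the terms without a level we apply part (a). This gives $q=q(d,m)$ with
\begin{equation}\label{eq:full}
 \cF\,\cP(V,K)\subset K^q\,\cP(W,K^q)+K^{-1/4}\,\cP+\cN.
\end{equation}
Now fix $K=R^\kappa$ by requiring that $\Lambda:=K^{2q+1}=R^{\gamma/5}$. Note that $\kappa$ does not depend on any complexity bound. Put
\[ S=\{|x|\le R,\ V\le K\},\qquad\Sigma=\{R/2<|\xi|\le R,\ T\le K\},\qquad A=\One_S\One_\Sigma(D)\One_S. \]

If $(E,\theta)$ has $W$-level $K^q$, then $|E\cap\Sigma|<|E|/\Lambda$. Otherwise Lemma \ref{lem:point} would give a point with $|z|\ge R/2$ and $T+V+U\lesssim\Lambda^4=R^{4\gamma/5}$, which is impossible for large $R$. Thus multiplication by $\One_\Sigma$ maps the first term on the right of \eqref{eq:full} into $K^{-1/2}\cP$.

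Let $\cP_S$ be the hull of the packets supported in $S$, and let $g$ be such a packet. If its support has measure below a sufficiently large negative power of $R$, then $\cF g$ is negligible, because $\|g\|_1$ is tiny. Otherwise $g\in\cL\,\cP(V,K)+\cN$ by Lemma \ref{lem:chart}. We use \eqref{eq:full}, multiply by $\One_\Sigma$, and transform back with Proposition \ref{prop:fourier}(a). The result is
\begin{equation}\label{eq:contr}
 A\,\cP_S\subset K^{-1/5}\,\cP_S+\cN.
\end{equation}

The complexity increases in \eqref{eq:contr}, but the gain is the same for every complexity. We can therefore iterate any fixed number $M$ of times. We may assume $|S|>0$. With the packets $g_\xi=|S|^{-1/2}e^{ix\cdot\xi}\One_S$ we have
\[ A=(2\pi)^{-d}|S|\int_\Sigma(\,\cdot\mid g_\xi)\,g_\xi\,d\xi, \]
and hence $\|A\|^{M+1}=\|A^{M+1}\|\lesssim R^{2d}(K^{-M/5}+R^{-N})$. Take $M\ge20d/\kappa$ and $N\ge\kappa M$. Then $\|A\|^{M+1}\lesssim K^{-M/10}$, so
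\[ \|\One_S\One_\Sigma(D)\|=\|A\|^{1/2}\lesssim K^{-1/40}. \]
The claim follows with $\delta=\kappa/50$.
\end{proof}

\begin{proof}[Proof that (ii) implies (iii) and (iv)]
Condition (ii) holds for $\widehat H$ as well, so Proposition \ref{prop:block} also holds with the roles of $x$ and $\xi$ exchanged. The region $|x|>\rho$ of phase space is the disjoint union of the blocks
\[ \{R/2<|x|\le R,\ |\xi|\le R\}\quad\text{and}\quad\{\rho<|x|\le R/2,\ R/2<|\xi|\le R\}, \]
where $R=2\rho,4\rho,\dots$. Summing over them, we get for large $\rho$
\[ \bigl\|\One_{\{|x|>\rho,\ V\le\rho^\delta\}}(x)\,\One_{\{T\le\rho^\delta\}}(D)\bigr\|\le C\rho^{-\delta}, \]
and likewise with the roles exchanged. So the operator in (iii) is a norm limit of its truncations to $|x|,|\xi|\le\rho$, which are Hilbert--Schmidt.

For $u$ in the form domain the same bound gives
\begin{align*}
\|\One_{\{|x|>\rho\}}u\|&\le\|\One_{\{V>\rho^\delta\}}u\|+\|\One_{\{T>\rho^\delta\}}(D)u\|+C\rho^{-\delta}\|u\|\\
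&\le C\rho^{-\delta/2}(h[u]+\|u\|^2)^{1/2},
\end{align*}
and likewise for $\hat u$. Summation over dyadic $\rho$ yields (iv) with exponent $\delta/2$.
\end{proof}

\section{Failure of compactness}

In this section $\|\cdot\|$ denotes a non-archimedean absolute value, and the norm of a vector is the largest norm of its entries.

A \emph{real normed field} is a field $\KK\supset\RR$ with such an absolute value, satisfying
\[ \|f_1^2+\dots+f_n^2\|=\max_j\|f_j\|^2. \]
Nonzero real numbers then have norm $1$. We put $\cO=\{\|f\|\le1\}$. The residue field $\cO/\{\|f\|<1\}$ is formally real.

For $\rho>0$, the Gauss norm $\|\sum c_\gamma u^\gamma\|=\max\|c_\gamma\|\rho^{|\gamma|}$ makes $\KK(u)$ a real normed field. Unless stated otherwise we take $\rho=1$. Let $\KK[[u]]_b$ be the ring of formal series with bounded coefficients, with the supremum norm. Letting $\rho\uparrow1$, we see that its fraction field is a real normed field too.

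If $D_1,\dots,D_n$ are commuting $\RR$-linear derivations of $\KK$ with $\|D_jf\|\le\|f\|$, the \emph{Taylor map}
\[ f\mapsto\sum_\gamma D^\gamma f\,u^\gamma/\gamma! \]
is an isometric homomorphism into $\KK[[u]]_b$ that turns $D_j$ into $\partial/\partial u_j$. It sends $f\neq0$ to $f$ times a unit of $\cO[[u]]$. We can apply it to the fraction field of $\KK[[u]]_b$ with its partial derivatives. This replaces given series by series over a larger field, and we call it \emph{recentering}. Recentering preserves norms and differential identities. Afterwards, every nonzero rational expression in the given series and their derivatives is a constant times a unit.

\begin{definition}
A \emph{formal box} for $H$ over $\KK$ consists of $\Phi\in\KK[[a]]_b^d$ and $\theta\in\KK[[a]]_b$, $a=(a_1,\dots,a_d)$, such that $\det\Phi'$ is a nonzero constant times a unit of $\cO[[a]]$, and
\[ \|\Phi(0)\|>1,\qquad V(\Phi)\in\cO[[a]],\qquad L(a,\alpha):=T\bigl(\Phi'^{-\top}(\nabla\theta+\alpha)\bigr)\in\cO[[a]][\alpha]. \]
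\end{definition}

\begin{proposition}\label{prop:box}
If (ii) fails, then $H$ or $\widehat H$ has a formal box over some real normed field.
\end{proposition}

\begin{proof}
(1) \emph{An absolute value on phase space.} For a finite set $\mathcal A$ of nonzero polynomials, let $U_{\mathcal A}$ be the Heisenberg function formed from all pairs in $\mathcal A$. For each $k\ge2$ choose a point $z$ with $|z|\ge k$ and $(T+V+U_{\mathcal A})(z)\le\log|z|$. Along a cofinal ultrafilter on the pairs $(\mathcal A,k)$ put
\[ \|f\|=\lim|f(z)|^{1/\log|z|},\qquad f\in\RR[z]. \]
This is finite, multiplicative and ultrametric, and it has the required property for sums of squares. Moreover,
\begin{equation}\label{eq:val}
 \|T\|,\|V\|\le1,\qquad\max_j\|z_j\|=e,\qquad\|\{f,g\}\|\le\|f\|\,\|g\|.
\end{equation}
If $\|f\|=0$, the last inequality shows that all derivatives of $f$ have norm $0$, so $f=0$. Thus $F=\RR(z)$ is a real normed field. The last inequality extends to $F$, since $\{f,g\}/(fg)$ turns products in either argument into sums. Passing to $\widehat H$ if necessary, we assume $\|x\|>1$.

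(2) \emph{Coordinates.} For $f\in(F^\times)^{2d}$ put $J(f)=\|\det(\partial f/\partial z)/(f_1\cdots f_{2d})\|$ and $\pi_{ij}=\{f_i,f_j\}/(f_if_j)$. Then $J(f)^2=\|\det\pi\|\le1$. For $n\ge2$ choose $f$ with $J(f)\ge(1-1/n)\sup J$. The derivations defined by $D_if_j=\delta_{ij}f_j$ commute. By Cramer's rule and the chain rule,
\[ \|D_ig\|\le(1-1/n)^{-1}\|g\|,\qquad\{g_1,g_2\}=\sum_{i,j}\pi_{ij}D_ig_1D_jg_2. \]
Let $\KK$ be the field of bounded sequences in $F$, modulo those whose norm tends to $0$ along a free ultrafilter on the indices $n$. It is a real normed field containing $F$. The derivations chosen for the various $n$ induce commuting derivations of $\KK$ with $\|D_ig\|\le\|g\|$.

The Taylor map now gives series $z(u)\in\KK[[u]]_b^{2d}$ with
\begin{equation}\label{eq:keep}
 \|x(0)\|>1,\qquad T(\xi(u)),\,V(x(u))\in\cO[[u]].
\end{equation}
It also gives a matrix $\pi(u)$ over $\cO[[u]]$ such that $z'\pi z'^\top$ is the standard symplectic matrix. So $u$ is a system of formal coordinates, and $\pi(u)$ is the Poisson tensor in these coordinates.

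(3) \emph{Canonical coordinates.} Recenter, and let $h_1$ be an entry of $\pi(0)$ of largest norm. Then $\pi/h_1$ is a Poisson tensor over $\cO[[u]]$, and one of its entries is a unit. By Weinstein's splitting theorem \cite{We}, a change of coordinates in $\cO[[u]]$ fixing the origin gives
\[ \pi=h_1\,\partial_1\wedge\partial_2+\pi_1(u_3,\dots,u_{2d}), \]
where $\pi_1$ acts in the remaining variables. The usual proof applies over $\cO$: one straightens the Hamiltonian vector field of one coordinate to find a conjugate function, and then straightens the two commuting fields. For formal series this requires only division by units and integers.

We repeat the procedure with $\pi_1$, recentering each time. We arrive at $\pi=\sum_jh_j\,\partial_{2j-1}\wedge\partial_{2j}$ with $0<\|h_j\|\le1$. Substitute $u_{2j-1}=q_j$ and $u_{2j}=h_jp_j$. Then $(q,p)$ are canonical coordinates, and \eqref{eq:keep} still holds.

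(4) \emph{The box.} Recenter once more. The rows of $\partial x/\partial(q,p)$ at $0$ span a Lagrangian subspace of $\KK^{2d}$. Its intersection with $\cO^{2d}$ reduces to a Lagrangian subspace over the residue field, and this is transversal to some coordinate Lagrangian subspace. After some exchanges $(q_j,p_j)\mapsto(p_j,-q_j)$, the matrix $x_q(0)$ is therefore invertible and $B=x_q^{-1}x_p$ has its constant term over $\cO$. Because we recentered, $B$ has entries in $\cO[[q,p]]$ and $\det x_q$ is a constant times a unit.

The vector fields $\partial_{p_j}-\sum_kB_{kj}\partial_{q_k}$ annihilate $x$. Their commutators have only $q$-components and annihilate $x$, so they vanish. Hence there are first integrals $a\in\cO[[q,p]]^d$ with $a(q,0)=q$, and $x=\Phi(a)$ for $\Phi=x(\cdot,0)$. Since $p=0$ is Lagrangian, $\xi(q,0)\cdot d\Phi=d\theta$ for a bounded series $\theta$.

The canonical relations for $(x,\xi)$ give $\{a_j,a_k\}=0$ and $\{a_j,\xi\}=\Phi'(a)^{-\top}e_j$. So the coefficients of $\alpha\mapsto T(\xi+\Phi'(a)^{-\top}\alpha)$ are rational multiples of iterated brackets of the $a_j$ with $T(\xi)$. These lie in $\cO[[q,p]]$. Setting $p=0$ shows that $(\Phi,\theta)$ is a formal box.
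\end{proof}

\begin{remark}
Valuations compatible with a Poisson bracket, as in \eqref{eq:val}, are studied in Poisson algebra; see \cite{GZ} and the references there. The choice of a nearly maximal determinant in step (2) is familiar from \cite{NSW}.
\end{remark}

A formal box cannot simply be truncated, since its coefficients need not tend to $0$. We get around this as follows. In the directions in which $T$ moves the box, the motion is along straight lines and hence algebraic. In the other directions there is room to shrink the box slightly, and then the series converge.

\begin{proposition}\label{prop:alg}
If $H$ has a formal box, then it has an escaping family.
\end{proposition}

\begin{proof}
(1) \emph{Deformations.} Let $\KK_0$ be the fraction field of $\KK[[a]]_b$. A \emph{deformation} with parameters $s=(s_1,\dots,s_k)$, $k\ge0$, is a pair $\sigma\in\cO[[s,a]]^d$, $S\in\cO[[s,a]]$ with $\sigma(0,a)=a$, such that
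\[ \tilde\Phi=\Phi(\sigma)\quad\text{and}\quad\tilde\theta=\theta(\sigma)+S\quad\text{have entries in }\KK_0(s). \]
The pair $(a,0)$ is a deformation. Let $\delta=(\delta_1,\dots,\delta_d)$ be constant multiples of partial derivatives in $(s,a)$, and suppose that the matrix $\delta\sigma$ with columns $\delta_j\sigma$ is invertible. Then the chain rule gives
\begin{equation}\label{eq:chain}
 T\bigl((\delta\tilde\Phi)^{-\top}(\delta\tilde\theta+\alpha)\bigr)=L\bigl(\sigma,(\delta\sigma)^{-\top}(\delta S+\alpha)\bigr).
\end{equation}

Every deformation can be extended by a further parameter $s_+$. For $\beta\in\ZZ^d$ put
\[ \alpha_\beta=\sigma_a^{-\top}(\nabla_aS+\beta)\in\cO[[s,a]]^d,\qquad\xi=\tilde\Phi_a^{-\top}(\nabla_a\tilde\theta+\beta)\in\KK_0(s)^d. \]
Let $(\sigma^+,\alpha^+)$ be the formal solution of Hamilton's equations for $L$, with time $s_+$ and initial value $(\sigma,\alpha_\beta)$. Put
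\[ S^+=S+\beta\cdot a+\int_0^{s_+}\bigl(\alpha^+\cdot\partial_{s_+}\sigma^+-L(\sigma^+,\alpha^+)\bigr). \]
These series have coefficients in $\cO$. In the variables $(x,\xi)$ the flow is that of $T(\xi)$, so
\begin{align*}
\Phi(\sigma^+)&=\tilde\Phi+s_+\nabla T(\xi),\\
\theta(\sigma^+)+S^+&=\tilde\theta+\beta\cdot a+s_+\bigl(\xi\cdot\nabla T(\xi)-T(\xi)\bigr).
\end{align*}
Thus $(\sigma^+,S^+)$ is a deformation. At $s_+=0$ it satisfies $\sigma^+=\sigma$ and $\partial_{s_+}\sigma^+=\nabla_\alpha L(\sigma,\alpha_\beta)$.

(2) \emph{A maximal deformation.} Residues are now taken in the fraction field of $\KK[[s,a]]_b$. Let $r$ be the rank of the residue of $\partial\sigma/\partial s$, that is, the largest size of a minor of norm $1$. Choose a deformation for which $r$ is maximal.

Setting $s_+=0$ does not increase norms. By maximality, the residue of $\nabla_\alpha L(\sigma,\alpha_\beta)$ therefore lies in the span of the residues of the $\partial_{s_j}\sigma$, for every $\beta\in\ZZ^d$. The residues of the $\alpha_\beta$ are Zariski dense. So the same holds for every coefficient of the polynomial $\nabla_\alpha L(\sigma,\alpha)$.

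After renumbering the variables, the matrix
\[ B=(\partial_{s_1}\sigma,\dots,\partial_{s_r}\sigma,\partial_{a_{r+1}}\sigma,\dots,\partial_{a_d}\sigma) \]
has $\|\det B\|=1$. The gradient of $\alpha\mapsto L(\sigma,B^{-\top}\alpha)$ is $B^{-1}\nabla_\alpha L$, and its last $d-r$ components have residue $0$. Hence there is $\rho\in(0,1)$ such that every monomial of $L(\sigma,B^{-\top}\alpha)$ containing one of $\alpha_{r+1},\dots,\alpha_d$ has a coefficient of norm at most $\rho^m$.

Adjoin a transcendental constant $\varepsilon$ with $\|\varepsilon\|=\rho$, and put
\[ \delta=(\partial_{s_1},\dots,\partial_{s_r},\varepsilon\partial_{a_{r+1}},\dots,\varepsilon\partial_{a_d}). \]
By the choice of $\rho$, all coefficients of \eqref{eq:chain} have norm at most $1$. We also have $\det\delta\tilde\Phi\ne0$, $\|V(\tilde\Phi)\|\le1$ and $\|\tilde\Phi\|>1$.

(3) \emph{Truncation.} Apply to $\tilde\Phi$ and $\tilde\theta$ the Taylor map of $\KK_0(\varepsilon)(s)$ for $\delta_{r+1},\dots,\delta_d$, with new variables $y$. This turns $\delta$ into the gradient with respect to $w=(s_1,\dots,s_r,y)$. The terms of degree $n$ in $y$ have norm $O(\rho^n)$, so the series converge in norm. The conditions just listed are open. After truncation we therefore have rational functions $\Phi_1,\theta_1$ of $w$ over the real normed field $\KK_1=\KK_0(\varepsilon)(s_{r+1},\dots,s_k)$ with
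\begin{equation}\label{eq:gauss}
\begin{gathered}
 \det\Phi_1'\ne0,\qquad\|\Phi_1\|>1,\qquad\|V(\Phi_1)\|\le1,\\
 \bigl\|T\bigl(\Phi_1'^{-\top}(\nabla\theta_1+\alpha)\bigr)\bigr\|\le1,
\end{gathered}
\end{equation}
in the Gauss norm with respect to $(w,\alpha)$.

(4) \emph{Real coefficients.} The conditions \eqref{eq:gauss} are a finite Boolean combination of inequalities $\|P(c)\|\le\|Q(c)\|$. Here $P,Q$ are real polynomials, and $c$ lists the coefficients of the numerators and denominators of $\Phi_1$ and $\theta_1$.

By the Baer--Krull theorem \cite{BCR}, $\KK_1$ has an ordering for which its valuation ring is convex. We pass to the real closure, with the convex hull of this ring. Cherlin and Dickmann \cite{CD} proved that the theory of real closed fields with a proper convex valuation ring eliminates quantifiers, in the language of ordered rings with the relation $\|f\|\le\|g\|$. Since $\RR$ is a common substructure, the same conditions have a solution $c$ in the field of real Puiseux series in $t$. By openness we may truncate these series. Replacing $t$ by a power of $t$ then gives an escaping family.
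\end{proof}

The last two propositions prove (v)$\Rightarrow$(ii). It remains to quantize an escaping family. There is no small parameter here, so the lower order terms produced by the change of variables could a priori have poles. The next lemma shows that they do not. Its method, which recovers the classical symbol from $p$-th powers in characteristic $p$, is that of Tsuchimoto \cite{Ts} and Belov-Kanel and Kontsevich \cite{BK}.

\begin{lemma}\label{lem:p}
Let $(\Phi,\theta)$ be an escaping family, $M=\Phi'^{-\top}$, and $P_j=\sum_lM_{jl}(-i\partial_l+\partial_l\theta)$ with $\partial_l=\partial/\partial w_l$. Then all coefficients of the differential operator $T(P)$ have nonnegative order.
\end{lemma}

\begin{proof}
The $P_j$ commute, since they are the operators $e^{-i\theta}D_je^{i\theta}$ in the coordinates $w$. Write
\[ T(P)=\sum_\gamma b_\gamma(-i\partial)^\gamma,\qquad T(M(\nabla\theta+\alpha))=\sum_\gamma c_\gamma\alpha^\gamma. \]
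The finitely many rational functions involved are quotients of polynomials over a finitely generated subring of $\CC$ that contains $i$ and the coefficients of $T$. Reduce modulo a maximal ideal containing none of their nonzero coefficients. This preserves the identities and the orders. So we may work over a finite field $k$ of characteristic $p$, in the ring $\mathcal D=k(t,w)\langle\partial_1,\dots,\partial_d\rangle$.

Define the order of an element of $\mathcal D$ as the least order of its coefficients. It is additive on products, because $k(w)\langle\partial_1,\dots,\partial_d\rangle$ has no zero divisors.

Let $Y_j=\sum_lM_{jl}\partial_l$, so that $Y_j\Phi_l=\delta_{jl}$. The element $Y_j^p$ acts on $k(t,w)$ as a derivation that kills $t$ and $\Phi$. This derivation is zero, since $\det\Phi'\ne0$. So $Y_j^p$ commutes with all functions, and is therefore a polynomial in the $\partial_l^p$. It has degree $p$ in $\partial$ and no constant term. Comparing principal symbols gives
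\[ Y_j^p=\sum_lM_{jl}^p\partial_l^p. \]
Now apply the automorphism $\partial_l\mapsto\partial_l+i\partial_l\theta$ and Jacobson's formula $(\partial_l+f)^p=\partial_l^p+f^p+\partial_l^{p-1}(f)$. Since $\partial_l^p(\theta)=0$, we get
\[ P_j^p=\sum_lM_{jl}^p\bigl((-i\partial_l)^p+(\partial_l\theta)^p\bigr). \]
The $P_j$ commute and the $\partial_l^p$ are central. Hence $T(P)^p=\sum_\gamma c_\gamma^p(-i\partial)^{p\gamma}$, and
\[ p\,\ord T(P)=p\,\min_\gamma\ord c_\gamma\ge0.\qedhere \]
\end{proof}

\begin{proof}[Proof that (i) implies (v)]
By unitary equivalence it suffices to consider an escaping family for $H$. Choose a closed cube of values of $w$ on which the lowest $t$-coefficients of all nonzero numerators and denominators involved do not vanish. On this cube, as $t\downarrow0$, the functions $V(\Phi)$ and $b_\gamma$ are bounded, $|\Phi|\to\infty$ uniformly, and $|\det\Phi'|\asymp t^\nu$ for some $\nu\in\ZZ$.

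By Lemma \ref{lem:tame}(a) and (c), $\Phi(t,\cdot)$ is injective on a subcube whose side does not depend on $t$. Let $\chi_t$ be a translate of a fixed nonzero test function, supported inside this subcube. Define $u_t\in C_c^\infty(\RR^d)$ by
\[ u_t(\Phi(t,w))=t^{-\nu/2}e^{i\theta(t,w)}\chi_t(w) \]
on the image of the subcube, and by $0$ elsewhere. Then $\|u_t\|_2\asymp1$, and $\|Vu_t\|_2$ is bounded. By Lemma \ref{lem:p}, so is $\|T(D)u_t\|_2$. The supports of the $u_t$ go to infinity. So the form domain is not compactly embedded in $L^2$, and $\sigma_{ess}(H)\ne\emptyset$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Back to concrete operators}

We first record that, for polynomials, compactness improves itself and is very stable.

\begin{corollary}\label{cor:stable}
Let $T,V\ge0$ be polynomials.
\begin{enumerate}[(a)]
\item If $\sigma_{ess}(H)=\emptyset$, then the eigenvalues satisfy $1+\lambda_k\ge ck^\eta$ for some $c,\eta>0$. In particular, $e^{-tH}$ is of trace class for every $t>0$.
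\item For any $\hbar,g,r,s>0$, the form sum $T(\hbar D)^r+gV^s$ has empty essential spectrum if and only if $H$ does.
\item Suppose $\sigma_{ess}(H)=\emptyset$. Let $V_+\ge0$ be measurable, with $V$ bounded on each set $\{V_+\le n\}$, and let $V_-$ be form small with respect to $T(D)+V_+$. Then $\sigma_{ess}(T(D)+V_+-V_-)=\emptyset$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The Golden--Thompson inequality gives $\operatorname{tr}e^{-t(|x|^\delta+|D|^\delta)}\le Ct^{-2d/\delta}$. Now use (iv) and the min-max principle.

(b) The substitution $\xi\mapsto\hbar\xi$ multiplies Poisson brackets by a constant. So (ii) does not depend on $\hbar$, and we may take $\hbar=1$. If (ii) holds, then (iii) and the criterion of \cite{LSW} give discrete spectrum for $T(D)^r+gV^s$. If (ii) fails, it fails for the pair $(T^n,V^n)$ too. For an integer $n\ge r,s$, the form domain of $T(D)^n+V^n$ is continuously embedded in that of $T(D)^r+gV^s$. So the latter is not compactly embedded in $L^2$ either.

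(c) This follows from (iii) and the criterion of \cite{LSW}.
\end{proof}

\begin{corollary}
There is an algorithm that decides, for nonnegative polynomials $T,V$ with real algebraic coefficients, whether $\sigma_{ess}(T(D)+V)=\emptyset$.
\end{corollary}

\begin{proof}
Fix $n$. The existence of a Heisenberg function as in (ii), with at most $n$ terms and degrees at most $n$, is a first order statement about the real numbers. So is the existence of an escaping family for $H$ or $\widehat H$ with numerators and denominators of degree at most $n$. Both can be decided by Tarski's theorem. Test them for $n=1,2,\dots$. By Theorem \ref{thm:main}, exactly one of the two searches succeeds.
\end{proof}

In examples, (ii) is conveniently checked by a procedure that resembles H\"ormander's bracket condition and Kohn's multiplier algorithm.

\begin{corollary}\label{cor:bracket}
Let $T(\xi),V(x),p_1,\dots,p_n$ be a list of real polynomials on phase space. Suppose that each $p_j$ is either the Poisson bracket of two earlier entries, or is bounded on every set on which all earlier entries are bounded. If $\sum_j|p_j(z)|\to\infty$ as $|z|\to\infty$, then $\sigma_{ess}(H)=\emptyset$.
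\end{corollary}

\begin{proof}
Form $U$ from the pairs of nonzero entries whose brackets are used. For such a pair, $|\{f,g\}|\le U|f||g|$ wherever $U$ is finite. By induction, all $p_j$ are bounded on each sublevel set of $T+V+U$. So these sets are bounded.
\end{proof}

\begin{example}
Let $d=2$, $V=a(x)^2$ and $T=b(\xi)^2$. The list may then begin with $a$ and $b$.

(1) Let $a=x_1x_2$ and $b=\xi_1^2-\xi_2^2$. With $c=\{a,b\}$ we find
\[ \{a,c\}=2(x_2^2-x_1^2),\qquad\{c,b\}=-8\xi_1\xi_2. \]
By Corollary \ref{cor:bracket}, $(\partial_1^2-\partial_2^2)^2+x_1^2x_2^2$ has discrete spectrum.

(2) Let $a=x_1x_2$ and $b=2\xi_1\xi_2$. Then $\Phi=(w_1/t,tw_2)$, $\theta=0$ is an escaping family, and the spectrum is not discrete. In both (1) and (2), all sublevel sets of $T$ and $V$ are thin at infinity in the sense of \cite{LSW}.

(3) Let $a=x_1-x_2^l$ and $b=\xi_1-\xi_2^k$ with $k,l\ge2$. Taking the bracket of $b$ with $a$ $k$ times gives a nonzero multiple of $x_2^{k(l-1)}$. In the same way one obtains $\xi_2^{l(k-1)}$. So $(D_1-D_2^k)^2+(x_1-x_2^l)^2$ has discrete spectrum.
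\end{example}

\begin{remark}
The implication (i)$\Rightarrow$(iii) fails for general potentials, even for the Laplacian on the line. A potential made of high, narrow and increasingly dense spikes satisfies Molchanov's condition, although it vanishes on most of every unit interval. Corollary \ref{cor:stable}(a) fails for slowly growing potentials. Our exponents $\delta$ and $\eta$ are far from optimal, and we have not addressed the precise growth of the eigenvalues.
\end{remark}

\end{document}
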